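\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{problem}[theo]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ex}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\quat}{\mathbb{H}}
\newcommand{\fraks}{\mathfrak{s}}
\newcommand{\frakt}{\mathfrak{t}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tX}{\widetilde{X}}

\title[PSC and cobordism classes of cross-sections]{Positive scalar curvature and the homology cobordism classes of cross-sections}
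\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the homology cobordism classes of the homology $3$-spheres that occur as cross-sections of homology $S^1\times S^3$'s with positive scalar curvature. Over $\Z$ they are exactly the multiples of the Poincar\'e sphere, and over $\Q$ exactly the connected sums of spherical $3$-manifolds. We also extend the 10/8-type inequality of Konno and Taniguchi to arbitrary cross-sections, with the constants of the 10/8+4 theorem, and show that over $\Z$ its expected optimal form is equivalent to the 11/8-conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns two questions about a $4$-manifold $X$ with the homology of $S^1\times S^3$. The first is whether $X$ carries a metric of positive scalar curvature (PSC). The second is which spin $4$-manifolds are bounded by the hypersurfaces of $X$. Konno and Taniguchi \cite{KT20} linked them by a 10/8-type inequality. We show that a PSC metric in fact forces the hypersurface into one of a short list of homology cobordism classes.

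We begin with the first question. All manifolds are smooth and oriented. A \emph{rational} (resp.\ \emph{integral}) \emph{homology $S^1\times S^3$} is a closed $4$-manifold $X$ with the rational (resp.\ integral) homology of $S^1\times S^3$. A \emph{cross-section} is a closed connected hypersurface representing a fixed generator of $H_3(X;\Z)$. Suppose that $(X,\fraks)$ is spin, admits a PSC metric, and has a rational homology sphere $Y$ as a cross-section, and put $\frakt=\fraks|_Y$. J.~Lin \cite{Lin19} and Lin--Ruberman--Saveliev \cite{LRS18} proved that
\begin{equation}\label{eq:Lin}
\lambda_{SW}(X,\fraks)=-h(Y,\frakt),
\end{equation}
where $\lambda_{SW}$ is the Mrowka--Ruberman--Saveliev invariant \cite{MRS11} and $h$ is the Fr{\o}yshov invariant \cite{Fr10}. The main theorem of \cite{KT20} says that every compact spin $4$-manifold $M$ bounded by $(Y,\frakt)$ satisfies
\begin{equation}\label{eq:KT}
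b^+(M)\geq -\frac{\sigma(M)}{8}+h(Y,\frakt),
\end{equation}
and that $1$ (resp.\ $2$) can be added on the right if $b^+(M)$ is odd (resp.\ positive and even). Later Konno and Taniguchi \cite{KT23} showed that the Seiberg--Witten Floer homotopy type of $(Y,\frakt)$ is locally equivalent to a sphere. To our knowledge, this is the strongest restriction on $Y$ obtained so far.

For $Y=S^3$, the second question is the geography problem for closed spin $4$-manifolds. Matsumoto's 11/8-conjecture \cite{Mat82} predicts that such a manifold of signature $-16p$ has $b^+\geq 3p$. It is still open. The best known bound, due to Furuta \cite{Fu01} and Hopkins--Lin--Shi--Xu \cite{HLSX}, is $b^+\geq q(p)$, where $q(p)=0$ for $p\leq0$, $q(1)=3$, and for $p\geq2$
\[
q(p)=\begin{cases}
2p+2, & p\equiv 1,2,5,6 \pmod 8,\\
2p+3, & p\equiv 3,4,7 \pmod 8,\\
2p+4, & p\equiv 0 \pmod 8.
\end{cases}
\]

A \emph{spherical $3$-manifold} is a quotient of $S^3$ by a finite subgroup of $SO(4)$ acting freely, with either orientation. Let $P=\Sigma(2,3,5)$ be the Poincar\'e sphere, oriented as the boundary of the negative definite $E_8$-plumbing, so that $h(P)=-1$. For $k\in\Z$, let $kP$ be the connected sum of $|k|$ copies of $P$ or $-P$, according to the sign of $k$. Our main theorem is the following.

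\begin{theo}\label{main}
Let $X$ be a closed connected $4$-manifold admitting a PSC metric, and let $Y$ be a rational homology $3$-sphere embedded in $X$.
\begin{enumerate}
\item If $b_2(X)=0$, then $Y$ is rational homology cobordant to a connected sum of spherical $3$-manifolds. If $X$ is spin, the cobordism can be chosen so that the induced spin structure of $Y$ extends over it.
\item If $H_2(X;\Z)=0$ and $Y$ is an integral homology sphere, then $Y$ is integral homology cobordant to $kP$, where $k=-h(Y)$.
\end{enumerate}
\end{theo}

\begin{rem}
If $S$ is a connected sum of spherical $3$-manifolds, then $S^1\times S$ has a PSC metric. So every class allowed by Theorem~\ref{main} occurs as a cross-section, and the theorem is the strongest possible restriction on the homology cobordism class of $Y$. It is strictly stronger than the restriction in \cite{KT23}. For instance, it excludes $\Sigma(2,3,17)$, whose Floer homotopy type is locally equivalent to that of $P$; see Section~\ref{sec:examples}.
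\end{rem}

The same method improves \eqref{eq:KT} and removes the hypothesis on the cross-section. Let $b^0(M)=b_2(M)-b^+(M)-b^-(M)$ be the nullity of the intersection form of $M$.

\begin{theo}\label{ineq}
Let $(X,\fraks)$ be a spin rational homology $S^1\times S^3$ admitting a PSC metric, and let $Y$ be any cross-section. Let $M$ be a compact spin $4$-manifold bounded by $(Y,\fraks|_Y)$. Then
\[
p:=\frac12\left(-\frac{\sigma(M)}{8}-\lambda_{SW}(X,\fraks)\right)
\]
is an integer, and
\[
b^+(M)+\left\lfloor \frac{b^0(M)}{2}\right\rfloor\geq q(p).
\]
In particular, $b_2(M)\geq-\frac{10}{8}\sigma(M)-2\lambda_{SW}(X,\fraks)+4$ if $p\geq2$.
\end{theo}

If $b_1(Y)=0$, then $b^0(M)=0$ and $2p$ is the right-hand side of \eqref{eq:KT}, so Theorem~\ref{ineq} contains all three inequalities of \cite{KT20}. In that case it can also be extracted from \cite{KT23} and \cite{HLSX}. For general $Y$, a correction to $b^+(M)$ is necessary (Example~\ref{ex:nullity}).

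One expects the optimal bound to be $3p$ rather than $q(p)$. We do not prove this. Over $\Z$, however, Theorem~\ref{main} reduces it exactly to the closed case.

\begin{cor}\label{cor:118}
Consider integral homology spheres $Y$ that are cross-sections of integral homology $S^1\times S^3$'s with PSC metrics. For a compact spin $4$-manifold $M$ bounded by $Y$, put $p(M)=\frac12(-\sigma(M)/8+h(Y))$.
\begin{enumerate}
\item The inequality $b^+(M)\geq 3p(M)$ holds for all such $Y$ and $M$ if and only if the 11/8-conjecture is true.
\item For every such $Y$ and every integer $p\geq\max\{0,h(Y)\}$, there is an $M$ with $p(M)=p$ and $b^+(M)=3p$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{main} we may assume that $Y=kP$, so that $\sigma(M)=-16p(M)-8k$. Let $E\subset K3$ be the negative definite $E_8$-plumbing and $E'$ its complement. Then $\partial E=P$ and $\partial E'=-P$, and $(b^+,\sigma)$ equals $(0,-8)$ for $E$ and $(3,-8)$ for $E'$.

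If $k\leq0$, capping $M$ with $|k|$ copies of $E$ gives a closed spin manifold with $b^+=b^+(M)$ and $\sigma=-16p(M)$. If $k>0$, capping with $k$ copies of $E'$ gives one with $b^+=b^+(M)+3k$ and $\sigma=-16(p(M)+k)$. In both cases the 11/8-conjecture gives $b^+(M)\geq3p(M)$. The converse is the case $Y=S^3$.

For (2), start with the boundary connected sum of $k$ copies of $E$ if $k\geq0$, and of $|k|$ copies of $E'$ if $k<0$. Then take connected sums with $K3$.
\end{proof}

The proofs start from a minimal hypersurface $\Sigma\subset X$, which by Schoen--Yau \cite{SY79} and Perelman is a connected sum of spherical manifolds and copies of $S^1\times S^2$. The use of $\Sigma$ in this problem was proposed in \cite{Lin19} and \cite[Remark~1.2]{KT23}. In \cite[Section~4.4.3]{KT20} it is carried out when $\Sigma$ has no $S^1\times S^2$ summand. We remove these summands with $3$-handles, an operation close to the neck surgery of Bamler--Li--Mantoulidis \cite{BLM}. This gives Theorem~\ref{main}(1) quickly.

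Part (2) is harder, because $\Sigma$ can have spherical summands with nontrivial homology even when $X=S^1\times S^3$. We use the Fourier coefficients of their Fr{\o}yshov invariants to show that, after an explicit modification, these summands occur in pairs which can be glued to each other. For lens spaces in $S^4$, such a pairing was found by Donald \cite{Do15} using lattice embeddings, following Gilmer--Livingston \cite{GiL83}. Here we must treat all spherical manifolds, and we must control the action of the gluing maps on homology.

\section{Preliminaries}

Homology has integer coefficients unless stated otherwise. The \emph{odd part} of a finite abelian group is its subgroup of elements of odd order, and $\mu_m\subset\C$ is the group of $m$-th roots of unity.

\subsection{Surgery on cobordisms}

\begin{lem}\label{surgery}
Let $U$ be a compact connected $4$-manifold whose boundary is a nonempty union of rational homology spheres.
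\begin{enumerate}
\item Surgery on loops turns $U$ into a manifold $U'$ with the same boundary, the same $b^\pm$, and $H_1(U')\cong\Tor H_1(U)$, compatibly with the maps from $H_1(\partial U)$. Any given spin structure can be carried over to $U'$.
\item Deleting a neighborhood of an arc between two different boundary components replaces them by their connected sum. It changes neither $H_1$ nor the intersection form.
\item If $\partial U$ has two components and $b_1(U)=b_2(U)=0$, then $U$ is a rational homology cobordism. If also $H_1(U)=H_1(\partial U)=0$, it is an integral homology cobordism.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Do surgery on loops representing a basis of a complement of $\Tor H_1(U)$, with framings compatible with the spin structure if there is one. By duality $b_3=b_1+b_0(\partial U)-1$. Each surgery lowers $b_1$ and $b_3$ by one and raises the Euler characteristic by two, so it preserves $b_2$. It also preserves the signature.

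(2) The only nonzero relative homology group of $U$ modulo the complement of the arc is $H_3=\Z$. It is hit by the class of a boundary component at an end of the arc.

(3) The first claim follows from duality. For the second, $H^2(U)=0$ by universal coefficients. Hence $H_2(U,\partial U)=0$ and $H_2(U)=0$. Also $H_3(U)\cong H^1(U,\partial U)$ is generated by either boundary component.
\end{proof}

We use two more standard facts about a manifold $U$ as in the lemma. Its rational intersection form is nondegenerate. If $b_2(U)=0$, the linking form of $\partial U$ vanishes on the kernel of $H_1(\partial U)\to H_1(U)$.

\subsection{Minimal hypersurfaces}

\begin{prop}\label{hypersurface}
Let $X$ be a closed connected $4$-manifold with a PSC metric, and let $Y\subset X$ be a closed connected nonseparating hypersurface. Then $Y$ is homologous to a connected embedded hypersurface
\begin{equation}\label{eq:Sigma}
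\Sigma\cong S_1\#\cdots\#S_r\#\,n(S^1\times S^2),\qquad r\geq1,\ n\geq0,
\end{equation}
with each $S_i$ spherical. If $b_1(X)=1$, then $\Sigma$ can be taken stable and minimal.
\end{prop}

\begin{proof}
By \cite{SY79}, the class $[Y]$ is a sum of classes of disjoint embedded stable minimal hypersurfaces, each of which admits a PSC metric. Each has the form \eqref{eq:Sigma} by \cite{GL83} and Perelman's work; see \cite[Theorem~1.3]{BLM}. If $b_1(X)=1$, one of them is nonseparating, hence generates $H_3(X)$, and we are done.

In general, choose an embedded representative of $[Y]$ whose components have the form \eqref{eq:Sigma} and are as few as possible. Direct the edges of its dual graph by the coorientation. If two edges had the same initial vertex or the same terminal vertex, we could tube the two components together. So the graph is a directed path or a directed cycle. It is not a path, since $[Y]\neq0$. In a cycle all components are homologous, and $[Y]$ is primitive, so there is only one component.
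\end{proof}

Write $S=S_1\sqcup\dots\sqcup S_r$, and let $R$ be the standard cobordism from $S$ to $\Sigma$ made of $1$-handles. Viewed from $\Sigma$, it is made of $3$-handles. So every spin structure on $\Sigma$ extends over $R$, and $H_1(\Sigma)\cong H_1(R)$. The latter isomorphism identifies $\Tor H_1(\Sigma)$ with $H_1(S)$.

\subsection{Fr{\o}yshov invariants of spherical manifolds}\label{sec:h}

The invariant $h(Y,\frakt)$ of a spin$^c$ rational homology sphere is additive under connected sum, changes sign with the orientation, and is invariant under spin$^c$ rational homology cobordism \cite{Fr10}. For a PSC metric it is a linear combination of the eta invariants of the Dirac and signature operators \cite{Fr10,Ma03}. In the spin case this reads
\begin{equation}\label{eq:hpsc}
h(Y,\frakt)=\ind_\C D^+(N)+\frac{\sigma(N)}{8},
\end{equation}
where $N$ is a spin filling and the index is taken with the Atiyah--Patodi--Singer boundary condition.

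Every spherical manifold is $\pm S^3/\Gamma$ for some $\Gamma\subset U(2)$. Let $\frakt_0$ be the spin$^c$ structure induced from $\C^2$, and let $L_\rho$ be the flat line bundle of a character $\rho:\Gamma\to U(1)$. Donnelly's formula for eta invariants \cite{Don78} gives
\begin{equation}\label{eq:eta}
h(S^3/\Gamma,\frakt_0\otimes L_\rho)=\kappa_\Gamma-\frac{1}{|\Gamma|}\sum_{g\neq1}\frac{\rho(g)}{\det(1-g^{-1})},
\end{equation}
with $\kappa_\Gamma$ independent of $\rho$; see \cite[Section~2]{Ba24}. Other conventions change the sign or replace $\rho$ by $\bar\rho$, and this will not matter.

Let $\Gamma'$ be the commutator subgroup and $H=\Gamma/\Gamma'=H_1(S^3/\Gamma)$. For a nontrivial coset $y\in H$, define
\[
\tau(y)=\frac{1}{|\Gamma'|}\,\Biggl|\sum_{g\in y}\frac{1}{\det(1-g)}\Biggr|.
\]
Note that $\tau(-y)=\tau(y)$.

\begin{lem}\label{fourier}
For any spin$^c$ structure $\frakt$ on $\pm S^3/\Gamma$, there are numbers $c(y)\in\C$ such that
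\[
h(\pm S^3/\Gamma,\frakt\otimes L_\rho)=\sum_{y\in H}c(y)\rho(y)\quad\text{for all }\rho,\qquad |c(y)|=\frac{\tau(y)}{|H|}\quad\text{for }y\neq0.
\]
\end{lem}

\begin{proof}
Group the terms of \eqref{eq:eta} by cosets. Changing $\frakt$ or the orientation multiplies each $c(y)$ by a root of unity.
\end{proof}

We need $\tau$ only when the $2$-primary part of $H$ is \emph{not} a nontrivial cyclic group. By the classification of spherical manifolds \cite{Mi57,Sc83}, $\Gamma$ is then conjugate in $O(4)$ to one of the following groups. Here $Q_{4n},T^*,I^*\subset SU(2)$ are the binary dihedral, tetrahedral and icosahedral groups, and roots of unity act as scalars.

\smallskip
\noindent\textbf{Type L.} The group $\Gamma=H$ is cyclic of odd order and acts by a sum $\chi\oplus\chi'$ of faithful characters. Then
\begin{equation}\label{eq:L}
\tau(y)=|1-\chi(y)|^{-1}\,|1-\chi'(y)|^{-1}.
\end{equation}

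\noindent\textbf{Type D.} Here $\Gamma=Q_{4n}\times\mu_m$ with $n$ even and $\gcd(m,2n)=1$. Then $H=V\times\mu_m$ with $V\cong(\Z/2)^2$. On the three nonzero elements of $V$,
\begin{equation}\label{eq:D}
\tau\ \text{ takes the values }\ \tfrac12,\ \tfrac12,\ \tfrac n4.
\end{equation}
Indeed, two of the cosets consist of elements of trace zero. The third consists of the odd powers of $\operatorname{diag}(e^{\pi i/n},e^{-\pi i/n})$. The identity $\sum_{k=1}^{N-1}(4\sin^2\frac{\pi k}{N})^{-1}=\frac{N^2-1}{12}$, for $N=2n$ and $N=n$, shows that the sum over this coset is $n^2/4$.

\smallskip
\noindent\textbf{Type T.} Let $m$ be odd, and let $\varepsilon:T^*\to\mu_3$ be a surjection; its kernel is $Q_8$. Put
\[
H=\mu_3\times\mu_m\ \text{ if }3\nmid m,\qquad H=\{(\zeta^m,\zeta)\mid\zeta\in\mu_{3m}\}\ \text{ if }3\mid m.
\]
Then $\Gamma=\{\zeta g\mid g\in T^*,\ (\varepsilon(g),\zeta)\in H\}$ and $\Gamma'=Q_8$. The group $H$ is cyclic of order $3m$, and
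\begin{equation}\label{eq:T}
\tau(\omega,\zeta)=\frac{|1+\zeta^6|}{|1-\omega\zeta^4|\,|1-\bar\omega\zeta^4|}.
\end{equation}
To check this, use $\det(1-\zeta g)=1-\zeta\operatorname{tr}g+\zeta^2$. The traces on $Q_8$ are $2$, $-2$, and $0$ six times. On each other coset they are $1$ and $-1$, four times each. The denominator in \eqref{eq:T} vanishes only at the identity of $H$.

\smallskip
\noindent\textbf{Type I.} Here $\Gamma=I^*\times\mu_m$ with $\gcd(m,30)=1$, and $H=\mu_m$. The classical Molien series $(1+s^{30})/((1-s^{12})(1-s^{20}))$ of $I^*$ gives
\begin{equation}\label{eq:I}
\tau(\zeta)=\frac{|1-\zeta^{60}|}{|1-\zeta^{12}|\,|1-\zeta^{20}|\,|1-\zeta^{30}|}.
\end{equation}

In types L, T and I, the group $H$ is cyclic of odd order and $\tau$ never vanishes. We shall compare these functions by means of the following classical result; see \cite[\S12]{Mi66}.

\begin{lem}[Franz]\label{franz}
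Let $H$ be a cyclic group of order at least $3$. Consider functions on $H\setminus\{0\}$ of the form $\prod_\chi|1-\chi(y)|^{a_\chi}$, where $\chi$ runs over the faithful characters up to inversion and $a_\chi\in\Z$. If two such functions are equal and have the same value of $\sum a_\chi$, then they have the same exponents.
\end{lem}

\subsection{The 10/8+4 theorem}

The next statement is a routine combination of known results. Compare \cite{FF00} for the 10/8-inequality on orbifolds, and \cite{Ha26} for other relative uses of \cite{HLSX}.

\begin{prop}\label{hlsx}
Let $N$ be a compact connected spin $4$-manifold bounded by a disjoint union of spin spherical manifolds $(S_i,\frakt_i)$. Then $p=\frac12(-\sigma(N)/8+\sum_ih(S_i,\frakt_i))$ is an integer, and $b^+(N)\geq q(p)$.
\end{prop}

\begin{proof}
By Lemma~\ref{surgery} we may assume that $b_1(N)=0$ and that $\partial N$ is the connected sum of the $S_i$, which has a PSC metric. By \eqref{eq:hpsc}, $p$ is the quaternionic index of $D^+(N)$. Assume that $p\geq1$.

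The Floer homotopy type of $\partial N$ is a sphere. So the relative Bauer--Furuta invariant \cite{Ma03,Ma14} is a stable $Pin(2)$-equivariant map $S^{p\quat}\to S^{b^+(N)\tilde\R}$ that restricts on $S^1$-fixed points to the inclusion of $S^0$. Here $\tilde\R$ is the sign representation. Such a map is a Furuta--Mahowald class of level $(p,b^+(N))$ in the sense of \cite{HLSX}. It exists only if $b^+(N)\geq q(p)$, by \cite{Fu01} for $p=1$ and by the main theorem of \cite{HLSX} for $p\geq2$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

If $Y$ separates $X$, we replace $X$ by $X\#(S^1\times S^3)$, which has a PSC metric \cite{GL80}, and we tube $Y$ to $\{\mathrm{pt}\}\times S^3$. So we assume that $Y$ is nonseparating. Let $\Sigma$, $S$ and $R$ be as in Section~2.2.

\subsection{The infinite cyclic cover}\label{sec:cover}

Let $\tX\to X$ be the infinite cyclic cover dual to $[Y]=[\Sigma]$, with deck transformation $t$. Both $Y$ and $\Sigma$ lift, and every lift separates the two ends of $\tX$. The next lemma makes no assumption on $Y$.

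\begin{lem}\label{zeroform}
If $b_2(X)=0$, then the intersection form on $H_2(\tX;\Q)$ vanishes.
\end{lem}

\begin{proof}
The exact sequence
\[
H_2(\tX;\Q)\xrightarrow{\,t-1\,}H_2(\tX;\Q)\to H_2(X;\Q)=0
\]
shows that $t-1$ is surjective. For classes $x,y$, consider the Laurent polynomial $\sum_k(t^kx\cdot y)z^k$. Replacing $x$ by $(t-1)x$ multiplies it by $z^{-1}-1$. So it is divisible by every power of $z-1$, and hence it is zero.
\end{proof}

Let $U\subset\tX$ be the compact connected region between a lift of $Y$ and a disjoint lift of $\Sigma$, lying on either side of it. Orient $U$ so that $\partial U=-Y\sqcup\Sigma$, and put
\[
\widehat U=U\cup_\Sigma(-R),\qquad \partial\widehat U=-Y\sqcup S.
\]
Since $\widehat U$ is obtained from $U$ by attaching $3$-handles, we have $H_1(\widehat U)=H_1(U)$, and $H_2(U)\to H_2(\widehat U)$ is onto. By Lemma~\ref{zeroform}, \emph{the intersection form of $\widehat U$ vanishes}. A spin structure on $X$ induces one on $\widehat U$.

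\begin{proof}[Proof of Theorem~\ref{main}(1)]
The boundary of $\widehat U$ consists of rational homology spheres, so its rational intersection form is both zero and nondegenerate. Hence $b_2(\widehat U)=0$. Lemma~\ref{surgery} turns $\widehat U$ into a rational homology cobordism from $Y$ to $S_1\#\cdots\#S_r$, which is spin if $X$ is.
\end{proof}

\subsection{Splitting the first homology}

For the rest of this section, $H_2(X)=0$ and $Y$ is an integral homology sphere.

\begin{defi}
Let $U$ be a compact connected $4$-manifold with $b_1(U)=b_2(U)=0$ and $\partial U=-Y\sqcup S_1\sqcup\dots\sqcup S_r$, where the $S_i$ are spherical. Write
\[
H_i=H_1(S_i),\qquad H=\bigoplus_iH_i,\qquad G=H_1(U),
\]
and let $\pi:H\to G$ be induced by inclusion. We call $U$ \emph{good} if
\begin{itemize}
\item[(G1)] $\pi$ is a split surjection whose kernel is isomorphic to $G$;
\item[(G2)] each $S_i$ has type L, D, T or I, and $\pi$ is injective on the odd part of $H_i$.
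\end{itemize}
\end{defi}

\begin{prop}\label{twogood}
There are two good manifolds with the same boundary whose maps $\pi_-$ and $\pi_+$ satisfy $\ker\pi_-\cap\ker\pi_+=0$.
\end{prop}

\begin{proof}
The group $H_1(X)$ is torsion-free, since $\Tor H_1(X)\cong\Tor H^2(X)\cong\Tor H_2(X)$. Let $W\subset\tX$ be the region between two lifts of $Y$, chosen so that a lift of $\Sigma$ lies in its interior. It is a union of copies of $X$ cut open along the homology sphere $Y$. By Mayer--Vietoris, $H_2(W)=0$ and $H_1(W)$ is torsion-free.

The lift of $\Sigma$ cuts $W$ into regions $U_-$ and $U_+$, and
\[
0\to H_1(\Sigma)\to H_1(U_-)\oplus H_1(U_+)\to H_1(W)\to0
\]
is exact. So the first map is an isomorphism on torsion subgroups. We saw above that $b_2(\widehat U_\pm)=0$. Apply Lemma~\ref{surgery}(1) to $\widehat U_\pm$, and let $G_\pm$ be the first homology groups of the results. Then
\[
(\pi_-,\pi_+):H\to G_-\oplus G_+
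\]
is an isomorphism. Thus $H=A\oplus B$ with $A=\ker\pi_-$ and $B=\ker\pi_+$.

The linking form $\lk$ on $H$ is the orthogonal sum of nondegenerate forms on the $H_i$, and it vanishes on $A$ and on $B$. Therefore $A\cong\Hom(B,\Q/\Z)\cong B$. This gives (G1) on both sides.

Suppose that for some prime $\ell$ the $\ell$-primary part of $H_i$ is cyclic of order $\ell^e>1$, with generator $x$. Write $x=a+b$ with $a\in A$ and $b\in B$. Both $a$ and $b$ are killed by $\ell^e$, while
\[
\lk(x,x)=2\lk(a,b)
\]
has order exactly $\ell^e$. Hence $\ell\neq2$, so $S_i$ has one of the four types. Moreover $a$ and $b$ both have order $\ell^e$, so $\pi_\pm$ are injective on $\langle x\rangle$. The odd part of $H_i$ is cyclic in all four types, so (G2) follows.
\end{proof}

\subsection{Relations from the Fr{\o}yshov invariant}

Let $U$ be good. We regard the sets $H_i\setminus\{0\}$ as disjoint subsets of $H$. For $y\in H_i\setminus\{0\}$, let $\wt(y)=\tau(y)/|H_i|$. For $w\in G\setminus\{0\}$, put
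\[
F(w)=\pi^{-1}(w)\cap\bigcup_iH_i.
\]

\begin{lem}\label{relation}
The set $F(w)$ cannot consist of a single element $y$ with $\wt(y)\neq0$. If it consists of two elements $y,y'$, then $\wt(y)=\wt(y')$.
\end{lem}

\begin{proof}
Fix a spin$^c$ structure $\fraks$ on $U$, and twist it by the flat line bundle of a character $\rho$ of $G$. The homology sphere $Y$ has only one spin$^c$ structure. So Lemmas~\ref{surgery} and~\ref{fourier} give
\[
h(Y)=\sum_ih(S_i,\fraks|_{S_i}\otimes L_{\rho\circ\pi})=\mathrm{const}+\sum_{w\neq0}\Biggl(\sum_{y\in F(w)}c(y)\Biggr)\rho(w),
\]
where $|c(y)|=\wt(y)$ and the constant is independent of $\rho$. This holds for every $\rho$, so $\sum_{y\in F(w)}c(y)=0$ for every $w\neq0$.
\end{proof}

\subsection{Removing the summands of type D}

Let $\mathcal D$ be the set of indices of type D. For $i\in\mathcal D$, write $\pi_1(S_i)=Q_{4n_i}\times\mu_{m_i}$, and let $V_i\cong(\Z/2)^2$ be the $2$-primary part of $H_i$. Let $G_2$ be the $2$-primary part of $G$. By (G1), $G_2\cong(\Z/2)^d$ with $d=|\mathcal D|$, and the subgroups $\pi(V_i)$ generate it.

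\begin{lem}\label{blocks}
Let $U$ be good. For each $i\in\mathcal D$, one of the following holds.
\begin{itemize}
\item[(a)] The kernel of $\pi|_{V_i}$ has order two, and the two elements outside it have the same weight.
\item[(b)] The map $\pi|_{V_i}$ is injective, and there is exactly one other $j\in\mathcal D$ with $\pi(V_j)=\pi(V_i)$. The resulting isomorphism $V_i\to V_j$ preserves weights.
\end{itemize}
\end{lem}

\begin{proof}
Let $w\in G_2\setminus\{0\}$. By (G2), $F(w)$ lies in $\bigcup V_i$. By \eqref{eq:D} and Lemma~\ref{relation}, it is empty or has at least two elements. Call $w$ \emph{attained} if $F(w)\neq\emptyset$. The attained elements span $G_2$.

Let $\mathcal B$ be any basis of $G_2$ consisting of attained elements. At least $2d$ elements of $\bigcup V_i$ map into $\mathcal B$. Each $V_i$ contains at most two of them, because its three nonzero elements sum to zero. Hence every $V_i$ contains exactly two, and $|F(w)|=2$ for $w\in\mathcal B$. Every attained element belongs to such a basis, so $|F(w)|=2$ for all attained $w$.

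In particular $\pi(V_i)\neq0$. If $\pi|_{V_i}$ is not injective, the two elements outside its kernel form a set $F(w)$, and Lemma~\ref{relation} gives (a).

Otherwise let $w_1,w_2,w_3$ be the nonzero elements of $\pi(V_i)$, and choose $\mathcal B$ to contain $w_1$ and $w_2$. The second element of $F(w_3)$ lies in some $V_j$ with $j\neq i$. Since $w_3\notin\mathcal B$, the other two nonzero elements of $V_j$ map into $\mathcal B$. Their images sum to $w_3=w_1+w_2$, so they are $w_1$ and $w_2$. Thus $\pi(V_j)=\pi(V_i)$, and each $F(w_k)$ consists of one element of $V_i$ and one of $V_j$. Lemma~\ref{relation} gives (b).
\end{proof}

\begin{lem}\label{onlyQ8}
For the manifolds of Proposition~\ref{twogood}, $n_i=2$ for all $i\in\mathcal D$.
\end{lem}

\begin{proof}
Let $\mathcal D'$ be the set of $i\in\mathcal D$ with $n_i>2$. By \eqref{eq:D}, these are exactly the indices for which one nonzero element $v_i\in V_i$ has a different weight from the other two. Let $i\in\mathcal D'$. In case (a) of Lemma~\ref{blocks} we have $\pi(v_i)=0$. In case (b) we have $j\in\mathcal D'$ and $\pi(v_j)=\pi(v_i)$. So $v=\sum_{i\in\mathcal D'}v_i$ lies in $\ker\pi$. This applies to both $\pi_-$ and $\pi_+$, so $v=0$ and $\mathcal D'$ is empty.
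\end{proof}

The surviving summands of type D are removed with a quotient of a disk bundle. For $m=1$, this is the familiar disk bundle over $\R P^2$ bounded by $S^3/Q_8$, minus a ball.

\begin{lem}\label{disk}
Let $Q=\pm S^3/(Q_8\times\mu_m)$ with $m$ odd, and let $x\in H_1(Q)$ have order two. There is a rational homology cobordism $C$ from $Q$ to a manifold $L$ of type L with the following properties. The map $H_1(Q)\to H_1(C)$ is onto with kernel $\langle x\rangle$, and $H_1(L)$ maps isomorphically onto the odd part of $H_1(C)$.
\end{lem}

\begin{proof}
Let $Q_8$ act on $S^3\subset\quat$ from the left and $\mu_m$ from the right. Let $e\in\{\mathbf i,\mathbf j,\mathbf k\}$ represent $x$. The map $z\mapsto z^{-1}ez$ makes $\langle e\rangle\backslash S^3$ a circle bundle over the sphere $S^2$ of unit imaginary quaternions. Let $\Delta$ be the associated disk bundle.

The group $\Lambda=(Q_8/\langle e\rangle)\times\mu_m\cong\Z/2\times\mu_m$ acts on $\Delta$, freely away from the zero section, and $\partial\Delta/\Lambda=Q$. On the zero section, $\Z/2$ acts antipodally and $\mu_m$ acts by rotations about the $\mathbf i$-axis. Since $m$ is odd, only the points $\pm\mathbf i$ can have nontrivial stabilizers. Their stabilizer is $\mu_m$, and $\Z/2$ exchanges them.

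Remove small invariant balls about these two points, and let $C$ be the quotient of the remainder $\Delta^\circ$. Its new boundary component $L$ is a quotient of $S^3$ by a free linear action of $\mu_m$. As $\Delta^\circ$ is simply connected, $\pi_1(C)=\Lambda$. The maps from $\pi_1(Q)$ and $\pi_1(L)$ are the obvious projection and inclusion. Finally $H_2(C;\Q)=H_2(S^2;\Q)^\Lambda=0$.
\end{proof}

\begin{prop}\label{oddgood}
There is a good manifold for which $H$ has odd order.
\end{prop}

\begin{proof}
Let $U$ be one of the manifolds of Proposition~\ref{twogood}. For each $i\in\mathcal D$ choose a nonzero $x_i\in V_i$ as follows. In case (a) of Lemma~\ref{blocks}, take $\pi(x_i)\neq0$. For a pair $\{i,j\}$ as in case (b), take $\pi(x_i)\neq\pi(x_j)$. The elements $\pi(x_i)$ then span $G_2$.

By Lemma~\ref{onlyQ8}, we can attach to each such $S_i$ the cobordism $C_i$ that Lemma~\ref{disk} provides for $x_i$. The result has $b_1=b_2=0$. By Mayer--Vietoris, its first homology is $G/\langle\pi(x_i)\mid i\in\mathcal D\rangle$, which is the odd part of $G$. Through $H_1(C_i)$, the first homology of the new boundary component is identified with the odd part of $H_i$. So the new map $\pi$ is the restriction of the old one to the odd parts, and (G1) and (G2) persist.
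\end{proof}

\subsection{Pairing the remaining summands}

\begin{prop}\label{pairs}
Let $U$ be good, with $H$ of odd order. The indices $i$ with $H_i\neq0$ can be partitioned into pairs $\{i,j\}$ with isomorphisms $\theta:H_i\to H_j$ such that, for all nonzero $y,y'\in H_i$,
\[
\pi(\theta y)=\pi(y),\qquad\tau(\theta y)=\tau(y),\qquad\lk(\theta y,\theta y')=-\lk(y,y').
\]
\end{prop}

\begin{proof}
Now each $H_i$ is cyclic, $\pi$ is injective on it, and no weight vanishes. So Lemma~\ref{relation} shows that every nonzero element of $\pi(H_i)$ lies in $\pi(H_j)$ for some $j\neq i$.

Fix a prime $\ell$, and denote by $[\ell]$ the subgroup of elements killed by $\ell$. Let $s=\dim G[\ell]$. By (G1), exactly $2s$ indices have $H_i[\ell]\neq0$, and the corresponding lines $\pi(H_i[\ell])$ span $G[\ell]$. Thus at least $s$ distinct lines occur, and each occurs for at least two indices. Hence each occurs for exactly two. As $\ell$ was arbitrary, no nonzero element of $G$ lies in three of the groups $\pi(H_i)$.

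Suppose that $H_i\neq0$. Considering a generator, we find $j\neq i$ with $\pi(H_i)\subset\pi(H_j)$, and then $k\neq j$ with $\pi(H_j)\subset\pi(H_k)$. By the previous paragraph, $k=i$ and $j$ is unique. So $\pi(H_i)=\pi(H_j)$, which defines the pairing and the map $\theta$.

We have $F(\pi(y))=\{y,\theta y\}$ and $|H_i|=|H_j|$, so $\tau(\theta y)=\tau(y)$ by Lemma~\ref{relation}. The last identity holds because $\lk$ vanishes on $\ker\pi$, which contains the elements $y-\theta y$.
\end{proof}

\begin{prop}\label{rigid}
Let $S_1$ and $S_2$ have type L, T or I, with nontrivial first homology groups $H_1$ and $H_2$. Every isomorphism $\theta:H_1\to H_2$ that preserves $\tau$ and reverses the sign of the linking form is induced by an orientation-reversing diffeomorphism.
\end{prop}

\begin{proof}
It suffices to find some diffeomorphism inducing $\theta$. It must reverse orientation, since a nondegenerate form on a nontrivial group of odd order differs from its negative.

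\emph{The types agree.} On elements of order three, $\tau=2/3$ in type T and $\tau=1/3$ in type L. Type I has no such elements. This separates T from L and I. In type I, the four characters in \eqref{eq:I} are faithful. Also $60\not\equiv\pm12,\pm20,\pm30\pmod m$, because $m>1$ is prime to $30$. So $\zeta^{\pm60}$ is the unique character with a positive exponent in \eqref{eq:I}, whereas \eqref{eq:L} has none. In both formulas the exponents sum to $-2$, so Lemma~\ref{franz} separates I from L.

\emph{Type L.} By Lemma~\ref{franz}, $\theta$ matches the characters $\chi,\chi'$ of the two groups, up to order and inversion. So the two real representations on $\R^4$ are isomorphic via $\theta$, and $\theta$ is induced by an isometry.

In types T and I, the order of the first homology determines the group $\Gamma$. So we may identify $S_1$ and $S_2$ as unoriented manifolds, and $\theta$ becomes multiplication by a unit $u$. Let $J$ be the antilinear isometry $(z_1,z_2)\mapsto(-\bar z_2,\bar z_1)$ of $\C^2$. It commutes with $SU(2)$ and inverts the scalars. Let $o$ be an element of the binary octahedral group outside $T^*$. It normalizes $T^*$ and inverts $\varepsilon$.

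\emph{Type I.} Comparing the positive exponents by Lemma~\ref{franz} gives $60u\equiv\pm60\pmod m$, so $u\equiv\pm1$. The map $J$ induces $-1$.

\emph{Type T with $3\nmid m$.} On the subgroup $\mu_m$, formula \eqref{eq:T} reads
\[
\tau(1,\zeta)=\frac{|1-\zeta^{12}|}{|1-\zeta^6|\,|1-\zeta^4|^2}.
\]
If $m>1$, these characters are faithful and $12\not\equiv\pm6,\pm4\pmod m$. So Lemma~\ref{franz} gives $u\equiv\pm1\pmod m$. Also $u\equiv\pm1\pmod3$. The maps $J$ and $o$ realize these two signs independently.

\emph{Type T with $3\mid m$.} Here $H\cong\mu_{3m}$, and $oJ$ normalizes $\Gamma$ and induces $-1$. So we may assume that $u\equiv1\pmod3$. The condition on linking forms gives $u^2\equiv\pm1\pmod{3m}$, and reduction modulo $3$ shows that the sign is $+$. Hence $u\equiv\pm1$ modulo each prime power dividing $3m$.

If $u\not\equiv1\pmod{3m}$, then $u\equiv-1\pmod\ell$ for some prime $\ell\neq3$ dividing $m$. Let $\alpha$ and $\beta$ be roots of unity of orders $3$ and $\ell$. Then $(\alpha\beta)^m=1$, and \eqref{eq:T} gives
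\[
\frac{|1+\beta^6|}{|1-\alpha\beta^4|^2}=\tau(\alpha\beta)=\tau(\alpha\beta^{-1})=\frac{|1+\beta^6|}{|1-\alpha\beta^{-4}|^2}.
\]
So $\alpha\beta^4=(\alpha\beta^{-4})^{\pm1}$, which means that $\beta^8=1$ or $\alpha^2=1$. Both are false. Hence $u\equiv1$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Let $U$ be the good manifold of Proposition~\ref{oddgood}, with the pairs and isomorphisms of Proposition~\ref{pairs}. For each pair, $-\theta$ also preserves $\tau$ and reverses the linking form. By Proposition~\ref{rigid}, it is induced by an orientation-reversing diffeomorphism $\phi:S_i\to S_j$. Glue $S_i$ to $S_j$ by $\phi$ for every pair, and call the resulting oriented manifold $U'$.

We glued along rational homology spheres, so $b_2(U')=0$. By Mayer--Vietoris, $H_1(U')$ is the direct sum of a free abelian group and the quotient of $G$ by the elements
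\[
\pi(y)-\pi(\phi_*y)=\pi(y)+\pi(\theta y)=2\pi(y).
\]
The elements $\pi(y)$ generate $G$, which has odd order. So this quotient is zero, and $H_1(U')$ is torsion-free.

Apart from $-Y$, the boundary of $U'$ consists of the $S_i$ with $H_i=0$. By the list in Section~\ref{sec:h}, these are copies of $S^3$ and $\pm P$. If there are none, remove a ball. Lemma~\ref{surgery} now gives an integral homology cobordism from $Y$ to a connected sum of copies of $S^3$ and $\pm P$. Since $P\#{-P}$ bounds a homology ball, $Y$ is homology cobordant to $kP$ for some $k$. Finally $h(Y)=kh(P)=-k$.
\end{proof}

\section{Proof of Theorem~\ref{ineq}}

Let $(X,\fraks)$ and $Y$ be as in Theorem~\ref{ineq}. Choose $\Sigma$ stable and minimal, as in Proposition~\ref{hypersurface}. Extend $\fraks|_\Sigma$ over $R$, and let $\frakt_i$ be the resulting spin structure on $S_i$.

\begin{lem}\label{lambda}
We have $\lambda_{SW}(X,\fraks)=-\sum_ih(S_i,\frakt_i)$.
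\end{lem}

\begin{proof}
The cobordism $R$ consists of $1$-handles. So it has a PSC metric that is a product near the boundary and round on $S$ \cite{GL80,Ga87}. Let $g_\Sigma$ be its restriction to $\Sigma$. By \cite[Lemma~4.1]{BLM}, a PSC metric on a $4$-manifold can be modified near a two-sided stable minimal hypersurface so that it remains PSC and becomes the product of an interval with any prescribed PSC metric. We may therefore assume that the metric of $X$ is $g_\Sigma+dt^2$ near $\Sigma$.

Let $N$ be a spin filling of $S$, and let $\tX_+\subset\tX$ be the positive side of a lift of $\Sigma$. Put $Z=N\cup_SR\cup_\Sigma\tX_+$. The Seiberg--Witten moduli space of a PSC metric on $X$ is empty, and $\sigma(N\cup R)=\sigma(N)$. So the definition of $\lambda_{SW}$ \cite{MRS11,LRS18} gives
\[
\lambda_{SW}(X,\fraks)=-\ind_\C D^+(Z)-\frac{\sigma(N)}{8}.
\]
The Dirac operator of $S$ is invertible. Hence $\ind_\C D^+(Z)$ is the sum of the Atiyah--Patodi--Singer indices of $N$ and of $R\cup\tX_+$. The second piece has uniformly positive scalar curvature, so its index is zero by the Weitzenb\"ock formula. Now apply \eqref{eq:hpsc}.
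\end{proof}

\begin{proof}[Proof of Theorem~\ref{ineq}]
We may assume that $M$ is connected. Fix a lift of $Y$ in $\tX$, and choose disjoint lifts of $\Sigma$ on both sides of it. Let $U_-$ and $U_+$ be the two regions between these lifts and the lift of $Y$, and form $\widehat U_\pm$ as in Section~\ref{sec:cover}. The spin manifolds
\[
N_\pm=M\cup_Y\widehat U_\pm
\]
both have boundary $\bigsqcup(S_i,\frakt_i)$. The intersection forms of $\widehat U_\pm$ vanish, so $\sigma(N_\pm)=\sigma(M)$. By Proposition~\ref{hlsx} and Lemma~\ref{lambda}, $p$ is an integer and
\begin{equation}\label{eq:Npm}
b^+(N_\pm)\geq q(p).
\end{equation}

Let $K_M$ and $K_\pm$ be the kernels of the maps from $H_1(Y;\Q)$ to $H_1(M;\Q)$ and $H_1(\widehat U_\pm;\Q)=H_1(U_\pm;\Q)$. By Mayer--Vietoris, the image of $H_2(M;\Q)\oplus H_2(\widehat U_\pm;\Q)$ in $H_2(N_\pm;\Q)$ has codimension $\dim(K_M\cap K_\pm)$. A positive definite subspace of this image has dimension at most $b^+(M)$. Therefore
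\begin{equation}\label{eq:loss}
b^+(N_\pm)\leq b^+(M)+\dim(K_M\cap K_\pm).
\end{equation}

We claim that $K_-\cap K_+=0$. A class $x$ in this intersection bounds rational chains on both sides of $Y$. Their difference is a class $z\in H_2(\tX;\Q)$ with $z\cdot f=\pm x\cdot f$ for all $f\in H_2(Y;\Q)$. By Lemma~\ref{zeroform} these numbers vanish, so $x=0$ by Poincar\'e duality on $Y$.

The map $H_2(M;\Q)\to H_2(M,Y;\Q)$ goes between spaces of equal dimension. Its kernel is the radical of the intersection form, and its cokernel is $K_M$. So $\dim K_M=b^0(M)$. By the claim, one of the two spaces $K_M\cap K_\pm$ has dimension at most $\lfloor b^0(M)/2\rfloor$. For that sign, \eqref{eq:Npm} and \eqref{eq:loss} give the stated inequality.

The last assertion follows from $b_2(M)=2b^+(M)+b^0(M)-\sigma(M)$ and $q(p)\geq2p+2$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Homology spheres that are never cross-sections}

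The Brieskorn spheres $\Sigma(2,3,6n-1)$, $n\geq1$, are linearly independent in the homology cobordism group \cite{Fu90,FS90}, and the first of them is $P$. So Theorem~\ref{main}(2) has the following consequence.

\begin{cor}\label{cor:brieskorn}
Let $Y$ be homology cobordant to a linear combination of the $\Sigma(2,3,6n-1)$ in which some $n\geq2$ has a nonzero coefficient. Then no integral homology $S^1\times S^3$ containing $Y$ admits a PSC metric.
\end{cor}

\subsection{The hypotheses}

\begin{ex}
Every closed connected $3$-manifold embeds in $\#_n(S^2\times S^2)$ for some $n$, namely in the double of an even $2$-handlebody that it bounds. After tubing, it embeds as a nonseparating hypersurface in the spin PSC manifold $(S^1\times S^3)\,\#\,\#_n(S^2\times S^2)$. So the hypothesis on $H_2(X)$ in Theorem~\ref{main} cannot be dropped.
\end{ex}

\begin{ex}\label{ex:nullity}
The Kummer $K3$ surface contains three disjoint tori of square zero with linearly independent classes. Let $Z$ be a boundary connected sum of their tubular neighborhoods, and let $M$ be the complement of $Z$. Then $\sigma(M)=-16$ and $b^+(M)=0$.

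Bundle automorphisms of $T^2\times D^2$ act transitively on its spin structures. So $Z$ embeds in a $4$-ball compatibly with the spin structures. After tubing, $\partial M=\#_3T^3$ is a cross-section of $S^1\times S^3$, and $p=1$. Since $b^+(M)<q(1)$, the term involving $b^0(M)$ in Theorem~\ref{ineq} cannot be omitted.
\end{ex}

\subsection{Comparison with other methods}

The results of \cite{Lin19,LRS18,KT20,KT23} impose no condition on the cross-section $Y$ beyond what follows from its Floer homotopy type being locally equivalent to a sphere. By Manolescu's computation \cite{Ma14}, the Floer homotopy type of $\Sigma(2,3,12n+5)$ is a wedge of that of $P$ with free cells. It is therefore locally equivalent to that of $P$, which is a cross-section of the PSC manifold $S^1\times P$. So those results do not exclude $\Sigma(2,3,12n+5)$ as a cross-section. Corollary~\ref{cor:brieskorn} excludes it for every $n\geq1$.

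Chodosh, Maximo and Mukherjee \cite{CMM} showed that a homology sphere which admits a PSC metric, or which bounds a compact $4$-manifold whose interior has a complete metric of uniformly positive scalar curvature, is a connected sum of copies of $S^3$ and $\pm P$. In the second case the end is a product. A cross-section, by contrast, is constrained only up to cobordism. Indeed, suppose that there is a homology cobordism from $kP$ to $Y$ with only $1$- and $2$-handles. Its double is obtained from $S^1\times kP$ by surgeries of codimension at least three, so it has a PSC metric by \cite{GL80,SY79}; compare \cite[Section~5]{DLVW}. This double contains $Y$ as a cross-section.

Theorem~\ref{main} thus determines the cobordism classes that occur, but not the individual manifolds in each class. We have not been able to extend the construction above to cobordisms with $3$-handles.

\begin{problem}
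Is every homology sphere that is homology cobordant to a multiple of $P$ a cross-section of some integral homology $S^1\times S^3$ with a PSC metric?
\end{problem}

\end{document}
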